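\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{bthm}{Theorem}
\newtheorem{bcor}{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\def\P{\mathbb{P}}
\def\O{\mathcal O}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\SEnd}{\mathcal{E}nd}
\newcommand{\SHom}{\mathcal{H}om}
\newcommand{\Av}{\mathbf{E}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\at}{at}

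\begin{document}

\title[Low rank Ulrich and aCM bundles on complete intersections]{Low rank Ulrich and aCM bundles on complete intersections of arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth complex complete intersection of dimension $n \ge 2$ and codimension $c$, not a linear space. We show that every Ulrich bundle on $X$ has rank at least $n-2$, whatever the degrees and the codimension, and that the rank is at least exponential in $n$ as long as $c=O(n)$. We also prove that arithmetically Cohen-Macaulay bundles of rank less than $n/2$ on $X$ split. Finally, for general $X$ and fixed $n$ and $c$, the least rank of an Ulrich bundle tends to infinity with the degree.
\end{abstract}

\maketitle

\section{Introduction}

By Lefschetz's theorem, a smooth complete intersection of dimension at least three has no line bundles other than those of the ambient space. One expects a similar rigidity for vector bundles with no intermediate cohomology, as long as their rank is small compared with the dimension.

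The first case to test is that of Ulrich bundles. Let $X \subset \P^{n+c}$ be a smooth complete intersection of dimension $n \ge 2$ and type $(d_1,\ldots,d_c)$, with $c \ge 1$ and all $d_i \ge 2$. A nonzero vector bundle $\E$ on $X$ is Ulrich if the twists $\E(-1),\ldots,\E(-n)$ have no cohomology (see \cite{es1,b2}). Such bundles exist by \cite{hub}, and the problem is to bound their rank $r$ from below.

Lopez and Raychaudhury \cite[Thm.~2]{lr1} proved that $r \ge 4$ if $n \ge 5$, and also if $n=4$ and $X$ is very general and not of type $(2)$ or $(2,2)$. The two hypotheses can be treated together by means of the following

\begin{defi}
We denote by $m=m(X)$ the largest integer $m \le \frac{n}{2}$ such that, for all $j \le m$, every algebraic class in $H^{2j}(X,\Q)$ is a multiple of $H^j$, where $H$ is the hyperplane class.
\end{defi}

Lefschetz's theorem gives $m \ge \lfloor \frac{n-1}{2} \rfloor$. The Noether-Lefschetz theorem (\cite{de}, \cite[Thm.~1.1]{sp}) gives $m=\frac n2$ when $n$ is even and $X$ is very general, unless $X$ is a quadric, an intersection of two quadrics or a cubic surface. Thus $m \ge 2$ in all the cases covered by \cite[Thm.~2]{lr1}.

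Later work has gone in two directions. For hypersurfaces, after \cite{bes,lr2}, Lopez, Raychaudhury and Takahashi \cite{lrt} obtained $r \ge 2m$ for $m \ge 21$, and a bound between $\frac{3m}{2}$ and $2m$ for $3 \le m \le 20$. In any codimension, Dhillon, Ramanathan and Visscher \cite{drv} and Lopez and Takahashi \cite{lt} found explicit divisors of $r$. The divisor in \cite{drv} grows exponentially with $m$ when the type is fixed, and it is a multiple of $2^m$ for hypersurfaces of even degree. However, these divisors are equal to $1$ when the $d_i$ have only large prime factors. For $c \ge 2$ we have found in the literature no bound better than $r \ge 4$ that holds for all types.

Our main result gives two such bounds.

\begin{bthm}
\label{main}
Let $X \subset \P^{n+c}$ be a smooth complete intersection of dimension $n \ge 2$ and type $(d_1,\ldots,d_c)$, with $c \ge 1$ and all $d_i \ge 2$. Let $m=m(X)$ and let $\E$ be an Ulrich bundle of rank $r$ on $X$. Then:
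\begin{itemize}
\item[(i)] $r \ge 2m$.
\item[(ii)] $\displaystyle r \ge \exp\Big(\frac{m^2}{1000\max\{m,c\}}\Big)$.
\end{itemize}
\end{bthm}

Part (i) contains \cite[Thm.~2]{lr1} and \cite[Thm.~1]{lrt}. It is sharp for $m=1,2$, as shown by the spinor bundles on the quadrics of dimension $3$ and $5$. By part (ii), the rank is at least exponential in $n$ whenever $c=O(n)$, and superpolynomial whenever $c=o(n^2/\log n)$, uniformly in the degrees. The constant $1000$ has not been optimized. In terms of the dimension, (i) reads as follows.

\begin{bcor}
\label{cor}
With $X$ and $r$ as above, we have $r \ge n-2$, and $r \ge n-1$ if $n$ is odd. If $n \ge 4$ is even and $X$ is general and not of type $(2)$ or $(2,2)$, then $r \ge n$.
\end{bcor}

Next we drop the Ulrich condition and keep only the vanishing of some intermediate cohomology.

\begin{bthm}
\label{acm}
Let $X$ be as in Theorem \ref{main} and let $\E$ be a vector bundle of rank $r \le m(X)$ on $X$. Assume that $H^i(\E(t))=0$ for $1 \le i \le 2r-1$ and all $t \in \Z$. Then $\E$ is a direct sum of line bundles $\O_X(a)$.

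In particular, every arithmetically Cohen-Macaulay bundle of rank $r<\frac n2$ on $X$ splits.
\end{bthm}

For hypersurfaces the last assertion follows from a theorem of Bruns \cite{bru}, and more is known in ranks $2$ and $3$ \cite{krr,rt1,rt2}. In higher codimension, Biswas and Ravindra \cite{br} proved that arithmetically Cohen-Macaulay bundles of rank $2$ split when $n \ge 4$, $X$ is general and $d_i \gg 0$. Theorem \ref{acm} gives this splitting on every smooth $X$ with $n \ge 5$, and on the very general fourfold of every type other than $(2)$ and $(2,2)$.

Our last result takes the degrees into account. It excludes any given rank when the degree is large, also on surfaces and threefolds.

\begin{bthm}
\label{deg}
Let $X$ be as in Theorem \ref{main} and general of its type, and let $D=\max_i d_i$. Then the rank $r$ of an Ulrich bundle on $X$ satisfies
$$r^2 \ge \frac{D^{n-1}}{2nc\,(n+c)!}.$$
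\end{bthm}

The statement that one would really like is $r \ge 2^{\lfloor (n-1)/2 \rfloor}$ for every Ulrich bundle on every $X$. This is the bound predicted for hypersurfaces by Buchweitz, Greuel and Schreyer \cite{bgs}. We do not prove it. By Theorem \ref{deg} it holds for the general $X$ of all but finitely many types, once $n$ and $c$ are fixed. On the other hand, when $c$ is much larger than $n^2$, the best bound that we obtain for all $X$ is the linear one.

A few words on the methods are in order. Theorem \ref{main}(i) follows the strategy of \cite{lrt}, which is to show that a Chern class of a rational twist of $\E$ is nonzero. The new ingredient is an estimate that does not depend on the type (Lemma \ref{series}). Theorem \ref{main}(ii) applies the Boij-S\"oderberg theory of Eisenbud and Schreyer \cite{es2} to tensor products of Ulrich bundles. That theory was used for rank bounds by Erman \cite{er}. The comparison of an Adams operation with a tensor power is modelled on Walker's proof of the total rank conjecture \cite{w}, and the Hilbert polynomial of $\SEnd(\E)$ appears, for a divisibility argument, in \cite{lt}. Theorem \ref{acm} comes from applying the Cayley-Hamilton theorem to the cohomology operators of Gulliksen and Eisenbud. Theorem \ref{deg} extends to higher codimension the familiar count of parameters for hypersurfaces (compare \cite{b1} and \cite[Cor.~1]{lr1}).

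\section{Notation and conventions}

The ground field is $\C$. The following notation is fixed from now on.

\begin{notation}\hfill
\begin{itemize}
\item $S=\C[x_0,\ldots,x_{n+c}]$, and $X \subset \P^{n+c}$ is a smooth complete intersection of dimension $n \ge 2$, defined by forms $f_1,\ldots,f_c$ of degrees $d_i \ge 2$. We set $R=S/(f_1,\ldots,f_c)$.
\item $d=\prod_i d_i$, $D=\max_i d_i$ and $s=\sum_i (d_i-1)$. Thus $K_X=(s-n-1)H$.
\item $H^i_*(\V)=\bigoplus_{t \in \Z} H^i(\V(t))$. A bundle $\V$ on $X$ is {\it aCM} (arithmetically Cohen-Macaulay) if $H^i_*(\V)=0$ for $0<i<n$.
\item For real $t$, $\chi(\V(t))$ is the value at $t$ of the Hilbert polynomial of $\V$.
\item $[z^j]G$ is the coefficient of $z^j$ in a power series $G$.
\item $\mathcal A$ is the family, with repetitions, of the numbers $(d_i/2\pi l)^2$, where $1 \le i \le c$, $l \ge 1$ and $d_i \nmid l$. We set
\begin{equation}
\label{phi}
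\Phi(x)=\prod_{i=1}^c \frac{d_i\sinh(x/2)}{\sinh(d_ix/2)}=\prod_{\alpha \in \mathcal A}(1+\alpha x^2)^{-1},
\end{equation}
the second equality being Euler's product formula for $\sinh$.
\end{itemize}
\end{notation}

\section{Generalities on Ulrich bundles on complete intersections}

We start with some standard facts.

\begin{lemma}
\label{ulr}
Let $\E$ be an Ulrich bundle of rank $r$ on $X$. Then:
\begin{itemize}
\item[(i)] $\E$ is aCM and $0$-regular, and $\chi(\E(t))=rd\binom{t+n}{n}$.
\item[(ii)] $H^0_*(\E)$ has a free resolution over $S$ whose $j$-th term is a sum of copies of $S(-j)$.
\item[(iii)] $\E^*(s)$ is Ulrich, and so is the restriction of $\E$ to a smooth hyperplane section.
\end{itemize}
\end{lemma}
\begin{proof}
See \cite[Prop.~2.1]{es1} and \cite[\S\S 2--3]{b2}. The assertion on $\E^*(s)$ is Serre duality.
\end{proof}

\begin{remark}
\label{red}
Theorem \ref{main} is trivial for $m=0$. If $m \ge 1$, restrict $\E$ to a general linear section $Y$ of dimension $2m$. This does not change the type or the rank. The class $\ch_j(\E_{|Y})$ is a multiple of $H^j$: for $j \le m$ by the definition of $m$, and for $j>m$ because $H^{2j}(Y,\Q)=\Q H^j$. Hence it is enough to prove the two inequalities of Theorem \ref{main} under the assumption
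\begin{equation}
\tag{$\ast$}
n=2m \ge 2, \quad \E \text{ is Ulrich of rank } r, \quad \ch(\E) \in \Q[H] \subseteq H^*(X,\Q).
\end{equation}
\end{remark}

The Chern character is then determined, as in \cite[Lemma 4.1]{lt} and \cite[Prop.~3.4]{drv}.

\begin{lemma}
\label{chern}
Assume $(\ast)$. Then
$$\td(X)=\Big(\frac{H}{1-e^{-H}}\Big)^{n+1}e^{-sH/2}\,\Phi(H)^{-1} \quad \text{and} \quad \ch(\E)=re^{sH/2}\,\Phi(H).$$
\end{lemma}
\begin{proof}
The first formula follows from the Euler and normal sequences. By Riemann-Roch and Lemma \ref{ulr}(i), for all $t$ we have
$$\int_X e^{tH}\ch(\E)\td(X)=rd\binom{t+n}{n}=r\int_X e^{tH}\Big(\frac{H}{1-e^{-H}}\Big)^{n+1}.$$
An element $\gamma$ of $\Q[H]$ is determined by the polynomial $\int_X e^{tH}\gamma$, and the second formula follows.
\end{proof}

The next two lemmas control the Hilbert polynomials of tensor products and of their direct summands.

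\begin{lemma}
\label{reg}
Let $n=2m$ and set $\rho=m(D-2)$. If $\E_1,\ldots,\E_k$ are Ulrich bundles on $X$, then $\V=\E_1 \otimes \cdots \otimes \E_k$ is $\rho$-regular.
\end{lemma}
\begin{proof}
Let $G_\bullet$ be a graded free resolution over $S$ of a graded $R$-module. The construction of Shamash and Eisenbud \cite[\S 7]{e} gives a free resolution over $R$ of the same module, with $j$-th term
$$\bigoplus_{a \in \mathbb N^c} G_{j-2|a|} \otimes_S R\big(-\textstyle\sum_i a_id_i\big), \qquad |a|=\sum_i a_i.$$
For the resolution in Lemma \ref{ulr}(ii), this term is generated in degrees at most $jD/2$. Sheafify these resolutions for $\E_2,\ldots,\E_k$, and tensor them with each other and with $\E_1$. We get a left resolution $\mathcal C_\bullet$ of $\V$ in which $\mathcal C_j$ is a sum of bundles $\E_1(-l)$ with $l \le jD/2$.

Let $i \ge 1$. To see that $H^i(\V(\rho-i))=0$ it suffices to check that $H^{i+j}(\mathcal C_j(\rho-i))=0$ for all $j \ge 0$. As $\E_1$ is aCM, we may assume that $i+j=n$. In that case
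$$\rho-i-l \ge \rho-n-\tfrac{j}{2}(D-2) \ge -n,$$
and $H^n(\E_1(t))=0$ for $t \ge -n$.
\end{proof}

\begin{lemma}
\label{bs}
Let $\V$ be a nonzero bundle on $X$ such that $\V$ is $a$-regular and $\V^*(s)$ is $b$-regular. Then $\frac{n!}{d\rk \V}\chi(\V(t))$ is a convex combination of polynomials $\prod_{j=1}^n(t-z_j)$ with $-b-n \le z_j \le a-1$.
\end{lemma}
\begin{proof}
A bundle on $\P^n$ is called supernatural if its Hilbert polynomial has $n$ distinct integer roots and each of its twists has at most one nonzero cohomology group. In particular, the twist by a root has no cohomology. By \cite[Thm.~0.5]{es2}, the cohomology table of any bundle on $\P^n$ is a finite linear combination, with positive coefficients, of cohomology tables of supernatural bundles.

Apply this to $\nu_*\V$, where $\nu : X \to \P^n$ is a finite linear projection, and note that $(\nu_*\V)^* \cong \nu_*(\V^*(s))$ by duality. Every supernatural bundle $\U$ that occurs inherits the vanishings of $\nu_*\V$. So $\U$ is $a$-regular and, by Serre duality, $\U^*$ is $b$-regular. Hence $H^0(\U(t)) \ne 0$ for $t \ge a$, and $H^n(\U(t)) \ne 0$ for $t \le -b-n-1$. The roots of $\chi(\U(t))$ therefore lie in $[-b-n,a-1]$. We conclude by comparing leading coefficients.
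\end{proof}

\section{The linear bound}

\begin{proof}[Proof of Theorem \ref{main}(i)]
By Remark \ref{red} we may assume $(\ast)$. Let $h_j>0$ be the $j$-th complete homogeneous symmetric function of the family $\mathcal A$, so that $\Phi(x)=\sum_{j \ge 0} h_j(-x^2)^j$ by \eqref{phi}. Set
$$A(z)=\sum_{j \ge 1}(2j-1)!\,h_jz^j.$$
Let $y_1,\ldots,y_r$ be obtained by subtracting $\frac s2 H$ from the Chern roots of $\E$. Lemma \ref{chern} gives $\sum_a e^{y_a}=r\Phi(H)$. Thus the odd power sums of the $y_a$ vanish, while $\sum_a y_a^{2j}=r(2j)!\,h_j(-H^2)^j$. It follows that
$$\prod_{a=1}^r(1+y_a)=\exp\Big(\sum_{k \ge 1}\frac{(-1)^{k-1}}{k}\sum_{a=1}^r y_a^k\Big)=\exp\big(-rA(-H^2)\big).$$
Suppose that $r<2m$. Then the left-hand side has no component in codimension $2m$. Since $H^{2m} \ne 0$, we get $[z^m]\exp(-rA(z))=0$. This contradicts Lemma \ref{series}.
\end{proof}

\section{The exponential bound}

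We prove two inequalities. The first one is effective when $s$ is small compared with $mD$, and the second one in the opposite case. As in Lemma \ref{reg}, we write $\rho=m(D-2)$.

\begin{lemma}
\label{adams}
Assume $(\ast)$. For every integer $k \ge 2$ we have
$$r^{k-1} \ge \left(\frac{k}{\pi e\,\big(1+\frac{ks}{2mD}\big)}\right)^{2m}.$$
\end{lemma}
\begin{proof}
Let $\V=\E^{\otimes k}=\bigoplus_{\zeta^k=1}\V_\zeta$ be the decomposition into eigenbundles for the cyclic permutation of the factors. By Lemmas \ref{ulr}(iii) and \ref{reg}, $\V$ is $\rho$-regular and $\V^*(s)=(\E^*(s))^{\otimes k}(-(k-1)s)$ is $(\rho+(k-1)s)$-regular. The same holds for $\V_\zeta$ and $\V_\zeta^*(s)$. The corresponding interval in Lemma \ref{bs} has midpoint
$$t_0=-\tfrac12\big((k-1)s+n+1\big)$$
and half-length $\rho+\frac12((k-1)s+n-1) \le mD+\frac{ks}{2}$. Therefore
\begin{equation}
\label{upper}
\Big|\sum_\zeta \zeta\,\chi(\V_\zeta(t_0))\Big| \le \frac{dr^k}{n!}\Big(mD+\frac{ks}{2}\Big)^n.
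\end{equation}

We now compute the left-hand side. For $g \in GL_r(\C)$, the composition of $g^{\otimes k}$ with the cyclic permutation has trace $\operatorname{tr}(g^k)$. By the splitting principle, $\sum_\zeta \zeta\ch(\V_\zeta)$ is then obtained from $\ch(\E)$ by multiplying all Chern roots by $k$. (This is Atiyah's description of the Adams operations \cite{at}.) So it equals $re^{ksH/2}\Phi(kH)$. In Riemann-Roch the exponential factors cancel by the choice of $t_0$, and Lemma \ref{chern} gives
$$\sum_\zeta \zeta\,\chi(\V_\zeta(t_0))=rd\,[x^n]\ \frac{\Phi(kx)}{\Phi(x)}\Big(\frac{x/2}{\sinh(x/2)}\Big)^{n+1}.$$
In the variable $w=-x^2$, the series on the right is
$$\prod_{\alpha \in \mathcal A}\frac{1-\alpha w}{1-k^2\alpha w}\ \prod_{l \ge 1}\Big(1-\frac{w}{4\pi^2l^2}\Big)^{-n-1}.$$
Every factor has nonnegative coefficients and constant term $1$. Keeping only one factor, with $\alpha=(D/2\pi)^2$, we see that the coefficient of $w^m$ is at least $(1-k^{-2})(kD/2\pi)^n$. Comparing with \eqref{upper} we find
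$$r^{k-1} \ge (1-k^{-2})\,n!\,\Big(\frac{kD}{\pi(2mD+ks)}\Big)^n.$$
Since $n! \ge e(n/e)^n$ and $e(1-k^{-2})>1$, the lemma follows.
\end{proof}

\begin{lemma}
\label{end}
Assume $(\ast)$. Then
$$\log r \ge \frac{m^2\sum_i(d_i^2-1)}{25\,(s+mD)^2}.$$
\end{lemma}
\begin{proof}
Let $Z_1,\ldots,Z_c$ be independent random variables, with $Z_i+\frac{d_i-1}{2}$ uniformly distributed on $\{0,\ldots,d_i-1\}$, and let $Z=\sum_i Z_i$. We write $\Av$ for the expected value. The distribution of $Z$ is symmetric about $0$, and
$$|Z| \le \frac s2, \qquad \Av[e^{xZ}]=\Phi(x)^{-1}, \qquad \sigma^2:=\Av[Z^2]=\frac1{12}\sum_i(d_i^2-1).$$
Set $T=s+mD$. We first claim that
\begin{equation}
\label{claim}
r^2 \ge \Av\big[(1+Z/T)^{2m}\big].
\end{equation}

Let $\F=\SEnd(\E)$ and $p(t)=\binom{t+n}{n}$. By Lemma \ref{chern} we have $\ch(\F)=r^2\Phi(H)^2$. In the Riemann-Roch integral, multiplication by $H$ amounts to applying $\partial_t=\frac{d}{dt}$. Hence
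$$\chi(\O_X(t))=d\,\Phi(\partial_t)^{-1}p(t-\tfrac s2), \qquad \chi(\F(t))=r^2d\,\Phi(\partial_t)\,p(t-\tfrac s2).$$
Since $\Phi(\partial_t)^{-1}q(t)=\Av[q(t+Z)]$ for any polynomial $q$, this gives
\begin{equation}
\label{mean}
\chi(\O_X(t))=d\,\Av[p(t-\tfrac s2+Z)], \qquad \Av[\chi(\F(t+Z))]=r^2d\,p(t-\tfrac s2).
\end{equation}
By Lemma \ref{reg}, the bundle $\F=(\E \otimes \E^*(s))(-s)$ is $(\rho+s)$-regular. A monic polynomial with real roots is convex to the right of its largest root. So, by Lemma \ref{bs}, the function $\chi(\F(t))$ is convex for $t \ge \rho+s-1$.

Let $u=\rho+s+\lfloor \frac s2 \rfloor$ and $v=u-\frac s2$. Then $u+Z$ takes values in the range of convexity. Moreover $\F(u)$ and its direct summand $\O_X(u)$ have no higher cohomology. By \eqref{mean} and Jensen's inequality,
$$d\,\Av[p(v+Z)]=h^0(\O_X(u)) \le h^0(\F(u))=\chi(\F(u)) \le \Av[\chi(\F(u+Z))]=r^2d\,p(v).$$
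Thus $r^2 \ge \Av\big[\prod_{i=1}^n(1+\frac{Z}{v+i})\big]$. When the product is expanded, only the even moments of $Z$ contribute. Since $0<v+i \le \rho+s+n=T$, we obtain \eqref{claim}.

To estimate the right-hand side of \eqref{claim}, set $\xi=m\sigma^2/T^2$ and $W=\prod_i(1+mZ_i/T)$. We have $W>0$ and $1+Z/T>0$, and by independence
$$\Av[W]=1, \qquad \Av[WZ/T]=\xi, \qquad \Av[W^2]=\prod_i\Big(1+\frac{m^2\Av[Z_i^2]}{T^2}\Big) \le e^{m\xi}.$$
Apply Jensen's inequality for the probability measure with density $W$, then Cauchy-Schwarz and \eqref{claim}:
$$(1+\xi)^m \le \Av\big[W(1+Z/T)^m\big] \le e^{m\xi/2}\,r.$$
Finally $\sigma^2 \le \frac{s(D+1)}{12} \le \frac{sD}{8}$ and $T^2 \ge 4smD$, so that $\xi \le \frac1{32}$. Therefore
$$\log r \ge m\Big(\log(1+\xi)-\frac{\xi}{2}\Big) \ge \frac{m\xi(1-\xi)}{2} \ge \frac{31}{64}m\xi=\frac{31}{768}\cdot\frac{m^2\sum_i(d_i^2-1)}{T^2},$$
and $\frac{31}{768}>\frac1{25}$.
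\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Again we may assume $(\ast)$.

Suppose first that $5s \le mD$. Take $k=200$ in Lemma \ref{adams}. As $\frac{200}{21\pi e}>1.11>e^{1/10}$, we get $r^{199} \ge e^{m/5}$, and so $\log r \ge \frac{m}{1000}$.

Suppose now that $5s>mD$. Then $s+mD<6s$, while $\sum_i(d_i^2-1) \ge \sum_i(d_i-1)^2 \ge s^2/c$. Lemma \ref{end} gives $\log r \ge \frac{m^2}{900c}$.

In both cases $\log r \ge \frac{m^2}{1000\max\{m,c\}}$.
\end{proof}

\section{Splitting of aCM bundles}

In this section $\E$ is any vector bundle of rank $r$ on $X$, and $M=H^0_*(\E)$.

We recall the cohomology operators of \cite[\S 1]{e}. Let $(F_\bullet,\partial)$ be a minimal graded free resolution of $M$ over $R$. Lift the matrices of $\partial$ to homogeneous matrices $\hat\partial$ over $S$ and write
\begin{equation}
\label{ops}
\hat\partial^2=\sum_{i=1}^c f_i\,\hat t_i.
\end{equation}
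The $\hat t_i$ reduce to chain maps $t_i : F_\bullet \to F_{\bullet-2}(-d_i)$, and so define classes $t_i \in \Ext^2_R(M,M)$. By Gulliksen's theorem (\cite{g}, see also \cite[\S 9.1]{av}), they make $\Ext^*_R(M,\C)$ into a finitely generated module over the polynomial ring $\C[t_1,\ldots,t_c]$.

Sheafification is exact, so it induces maps
$$\eta : \Ext^p_R(M,M) \to H^p_*(\SEnd(\E))$$
that are compatible with Yoneda products. We set $\lambda_i=\eta(t_i) \in H^2(\SEnd(\E)(-d_i))$.

Let $\at(\E) \in \Ext^1(\E,\E \otimes \Omega_X)$ be the Atiyah class, and let $\kappa_i \in \Ext^1(\Omega_X,\O_X(-d_i))$ be the components of the class of the conormal sequence. The next lemma is a form of the well-known expression of an obstruction class as a product of Atiyah and Kodaira-Spencer classes (see \cite{ht,km}). We include the argument.

\begin{lemma}
\label{atiyah}
We have $\lambda_i=\pm\,\kappa_i \circ \at(\E)$ and $\kappa_i \circ \at(\O_X(1))=0$.
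\end{lemma}
\begin{proof}
Let $\delta : R \to \Omega_R$ be the universal derivation, and use the same letter for that of $S$. Let $\mathcal P$ be the sheaf associated to the graded module $\Omega_R$. There is an exact sequence
\begin{equation}
\label{con}
0 \to \bigoplus_i \O_X(-d_i) \xrightarrow{(\delta f_i)} \O_X(-1)^{\oplus(n+c+1)} \to \mathcal P \to 0,
\end{equation}
whose pull-back along the natural inclusion $\iota : \Omega_X \to \mathcal P$ is the conormal sequence.

The map $\delta : \O_X(a) \to \mathcal P(a)$ is a connection with values in $\mathcal P$. Hence $\iota \circ \at(\O_X(a))=0$, which gives the second assertion. We also get such a connection on each term of the resolution $\widetilde F_\bullet$ of $\E$. Up to sign, $\iota \circ \at(\E)$ is then represented by the commutator of these connections with $\partial$. This is the chain map $\delta(\partial) : \widetilde F_\bullet \to \widetilde F_{\bullet-1} \otimes \mathcal P$ obtained by differentiating the entries of $\partial$.

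The matrices $\delta(\hat\partial)$ lift $\delta(\partial)$ to the middle term of \eqref{con}. Differentiating \eqref{ops} and restricting to $X$, we find
$$\delta(\hat\partial)\,\partial+\partial\,\delta(\hat\partial)=\sum_i t_i \otimes \delta f_i.$$
Thus the coboundary map of \eqref{con} sends $\iota \circ \at(\E)$ to $\pm(\lambda_1,\ldots,\lambda_c)$.
\end{proof}

\begin{lemma}
\label{ch}
If $c_j(\E) \in \Q H^j$ for $1 \le j \le r$, then $\lambda_i^r=0$ for all $i$.
\end{lemma}
\begin{proof}
Represent $\kappa_i$ by a $\bar\partial$-closed $(0,1)$-form with values in $T_X(-d_i)$, written in local coordinates as $\sum_a \kappa^a \otimes \frac{\partial}{\partial z_a}$. The substitution $dz_a \mapsto \kappa^a$, $d\bar z_a \mapsto d\bar z_a$ does not depend on the coordinates. It defines a multiplicative map $\varphi$ from $(p,q)$-forms to $(0,p+q)$-forms with values in $\O_X(-pd_i)$. Since $\bar\partial\kappa^a=0$, this map commutes with $\bar\partial$. The same holds for forms with values in $\SEnd(\E)$, and on classes of type $(1,1)$ the map $\varphi$ is, up to sign, composition with $\kappa_i$.

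Let $\Theta$ be the curvature of the Chern connection of a Hermitian metric on $\E$. It is a $\bar\partial$-closed form representing $\pm\at(\E)$. By Lemma \ref{atiyah}, in Dolbeault cohomology we have
$$\varphi([\Theta])=\pm\lambda_i \quad \text{and} \quad \varphi(H)=0.$$
Locally $\Theta$ is an $r \times r$ matrix over the commutative ring of forms of even degree. The Cayley-Hamilton theorem gives
$$\Theta^r=\sum_{j=1}^r(-1)^{j-1}\gamma_j\,\Theta^{r-j},$$
where $\gamma_j$ is a closed $(j,j)$-form representing a constant multiple of $c_j(\E)$. By the hypothesis and Hodge theory, $[\gamma_j]$ is a multiple of $H^j$ in $H^j(\Omega_X^j)$. So $\varphi([\gamma_j])=0$ for all $j$, and applying $\varphi$ to the identity above we get $\lambda_i^r=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{acm}]
Since $r \le m(X)$, Lemma \ref{ch} applies, and $\eta(t_i^r)=0$ for all $i$.

The complex $\SHom(\widetilde F_\bullet,\E)$ is a right resolution of $\SEnd(\E)$ by sums of twists of $\E$. It gives a spectral sequence
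$$E_1^{p,q}=H^q_*(\SHom(\widetilde F_p,\E)) \Rightarrow H^{p+q}_*(\SEnd(\E))$$
with $E_2^{p,0}=\Ext^p_R(M,M)$ and edge map $\eta$. By hypothesis the rows $1 \le q \le 2r-1$ are zero. From the second page on, every differential with target $E^{2r,0}$ starts in one of these rows or outside the first quadrant. Hence $\eta$ is injective on $\Ext^{2r}_R(M,M)$, and $t_i^r=0$ in this group.

The chain maps $t_i^r$ are therefore null-homotopic, and they act as zero on $\Ext^*_R(M,\C)$. By Gulliksen's theorem $\Ext^*_R(M,\C)$ is finite-dimensional, that is, $M$ has finite projective dimension over $R$.

If $\E$ is aCM, then $M$ is maximal Cohen-Macaulay, hence free by the Auslander-Buchsbaum formula. In general, localize at the irrelevant ideal. The module $M$ has depth at least $2r+1$ by hypothesis, and it is locally free on the punctured spectrum. As $R$ is Gorenstein, $M$ is a $(2r+1)$-st syzygy. The theorem of Evans and Griffith \cite{eg} says that, over a Cohen-Macaulay local domain containing a field, a $k$-th syzygy of finite projective dimension and of rank less than $k$ is free. So $M$ is free, and $\E=\widetilde M$ is a sum of line bundles $\O_X(a)$.

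The last assertion of the theorem follows, since $r<\frac n2$ implies $r \le m(X)$ and $2r-1<n$.
\end{proof}

\section{General complete intersections}

Let $B \subset \bigoplus_i S_{d_i}$ be the open set of those $(f_1,\ldots,f_c)$ that define a smooth complete intersection. By Lemma \ref{ulr}(i), an Ulrich bundle of rank $r$ is a quotient of $\O_X^{\oplus rd}$ with a fixed Hilbert polynomial. The quotients that are Ulrich bundles form an open subset $Q_r$ of a relative Quot scheme over $B$. We give $Q_r$ its reduced structure. It is of finite type, so its image in $B$ is constructible.

\begin{proof}[Proof of Corollary \ref{cor}]
The first two bounds follow from Theorem \ref{main}(i) and $m \ge \lfloor\frac{n-1}{2}\rfloor$. In the last case, for $r<n$, the same theorem shows that the image of $Q_r$ misses the very general point of $B$. Being constructible, it lies in a proper closed subset.
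\end{proof}

\begin{lemma}
\label{ext}
If $\E$ is an Ulrich bundle of rank $r$ on $X$, then $\dim \Ext^1_{\P^{n+c}}(\E,\E) \le 2ncDdr^2$.
\end{lemma}
\begin{proof}
Choose a flag of smooth linear sections $X_j \subset \P^{j+c}$ of dimensions $j=1,\ldots,n$. Set $\E_j=\E_{|X_j}$ and $\epsilon_j(t)=\dim\Ext^1_{\P^{j+c}}(\E_j,\E_j(t))$.

Let $j \ge 2$. The sequence $0 \to \E_j(t-1) \to \E_j(t) \to \E_{j-1}(t) \to 0$ and adjunction give
$$\epsilon_j(t) \le \epsilon_j(t-1)+\epsilon_{j-1}(t).$$
Also $H^1(\E_j(-2))=H^0(\E_j(-1))=0$, so the linear resolution of $\E_j$ shows that $\epsilon_j(-2)=0$. It follows that $\epsilon_j(-1) \le \epsilon_1(-1)$, and then
\begin{equation}
\label{curve}
\epsilon_n(0) \le \epsilon_1(0)+(n-1)\epsilon_1(-1).
\end{equation}

On the curve $X_1$ let $\F=\SEnd(\E_1)$. The normal bundle of $X_1$ is $\bigoplus_i \O_{X_1}(d_i)$, so the local-to-global spectral sequence gives
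$$\epsilon_1(t) \le h^1(\F(t))+\sum_i h^0(\F(d_i+t)).$$
As $\E_1$ is globally generated, $\F$ embeds in a sum of copies of $\E_1$, and therefore $H^0(\F(-1))=0$. Restricting to a hyperplane section we deduce that $h^0(\F(l)) \le r^2d(l+1)$ for $l \ge 0$. Since $K_{X_1}=(s-2)H$, Riemann-Roch gives $h^1(\F) \le h^1(\F(-1))=\frac12 r^2ds$. Hence, for $t=0,-1$,
$$\epsilon_1(t) \le r^2d\sum_i\Big(\frac{d_i-1}{2}+d_i+1\Big) \le 2cDdr^2.$$
We conclude by \eqref{curve}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{deg}]
Only finitely many ranks violate the inequality. So it is enough to prove it for every $r$ such that $Q_r \to B$ is dominant.

By generic smoothness there is then a point $q \in Q_r$, corresponding to a pair $(X,\E)$, at which the differential is surjective. In particular the induced map
$$T_qQ_r \to H^0(N_{X/\P^{n+c}})=\bigoplus_i R_{d_i}$$
is onto. Viewing $\E$ as a sheaf on $\P^{n+c}$, we also have a linear map $T_qQ_r \to \Ext^1_{\P^{n+c}}(\E,\E)$. A vector in the kernel of the latter gives a first order deformation $(X',\E')$ in which $\E'$ is a trivial deformation of the sheaf $\E$. Since $\E'$ is locally free on $X'$, the ideal of $X'$ is the annihilator of $\E'$. Hence $X'$ is the trivial embedded deformation. By Lemma \ref{ext} we obtain
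\begin{equation}
\label{count}
\dim R_D \le h^0(N_{X/\P^{n+c}}) \le \dim\Ext^1_{\P^{n+c}}(\E,\E) \le 2ncDdr^2.
\end{equation}

Now $R$ is free over a polynomial ring in $n+1$ linear forms, with one generator of degree $|k|=\sum_i k_i$ for each $k \in \prod_i\{0,\ldots,d_i-1\}$. Write $y_+=\max\{y,0\}$ and compare the sum below with an integral over $\prod_i[0,d_i]$:
$$\dim R_D \ge \frac{1}{n!}\sum_k(D-|k|)_+^n \ge \frac{d}{n!}\int_{[0,1]^c}\Big(D-\sum_i d_iu_i\Big)_+^n du \ge \frac{dD^n}{n!}\int_{[0,1]^c}\Big(1-\sum_i u_i\Big)_+^n du.$$
The last term equals $\frac{dD^n}{(n+c)!}$. Together with \eqref{count}, this proves the theorem.
\end{proof}

\appendix
\section{An estimate for complete symmetric functions}

Here we prove the numerical statement used for Theorem \ref{main}(i).

\begin{lemma}
\label{conv}
Let $b_j=\frac{(2j-1)!}{j!}$. Then $j\sum_{i=1}^{j-1}b_ib_{j-i} \le b_j$ for all $j \ge 2$.
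\end{lemma}
\begin{proof}
We have $(b_1,b_2,b_3,b_4)=(1,3,20,210)$. For $j=2,3,4$ the assertion reads $2 \le 3$, $18 \le 20$ and $196 \le 210$.

Let $j \ge 5$. The ratio $b_l/b_{l-1}=4l-6+\frac2l$ increases with $l$, so $b_ib_{j-i} \le b_2b_{j-2}$ for $2 \le i \le j-2$. The same formula shows that $b_{j-1} \ge 4(j-3)b_{j-2}$. Hence
$$\sum_{i=1}^{j-1}b_ib_{j-i} \le 2b_{j-1}+3(j-3)b_{j-2} \le \tfrac{11}{4}\,b_{j-1}.$$
We conclude because $\frac{11}{4}j \le 4j-6 \le b_j/b_{j-1}$.
\end{proof}

\begin{lemma}
\label{series}
Let $h_j$ be the complete homogeneous symmetric functions of a nonempty summable family of positive real numbers, and let $A(z)=\sum_{j \ge 1}(2j-1)!\,h_jz^j$. If $m \ge 1$ and $0<r<2m$, then
$$[z^m]\exp(-rA(z))<0.$$
\end{lemma}
\begin{proof}
A monomial of degree $j$ has at most $\binom ji$ monomial divisors of degree $i$. Therefore $h_ih_{j-i} \le \binom ji h_j$. Setting $a_j=(2j-1)!\,h_j=b_j\,j!\,h_j$, this becomes
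$$a_ia_{j-i} \le \frac{b_ib_{j-i}}{b_j}\,a_j.$$
Let $\theta=z\frac{d}{dz}$ and write $\preceq$ for coefficientwise inequality. By Lemma \ref{conv} we get $\theta(A^2) \preceq A$. Thus, for $k \ge 1$,
$$\theta(A^{k+1})=\frac{k+1}{2}A^{k-1}\theta(A^2) \preceq \frac{k+1}{2}A^k.$$
Let $u_k=\frac{r^k}{k!}[z^m]A^k$. Taking the coefficient of $z^m$ above, we find $0 \le u_{k+1} \le \frac{r}{2m}u_k$. Moreover $u_1=ra_m>0$, and $u_k=0$ for $k>m$. It follows that
$$-[z^m]\exp(-rA)=(u_1-u_2)+(u_3-u_4)+\cdots \ge \Big(1-\frac{r}{2m}\Big)u_1>0,$$
as required.
\end{proof}

\begin{thebibliography}{KRR}

\bibitem[At]{at} M.~F.~Atiyah. \textit{Power operations in $K$-theory}. Quart. J. Math. Oxford \textbf{17} (1966), 165--193.

\bibitem[Av]{av} L.~L.~Avramov. \textit{Infinite free resolutions}. In: Six lectures on commutative algebra, Progr. Math. \textbf{166}, Birkh\"auser, 1998, 1--118.

\bibitem[B1]{b1} A.~Beauville. \textit{Determinantal hypersurfaces}. Michigan Math. J. \textbf{48} (2000), 39--64.

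\bibitem[B2]{b2} A.~Beauville. \textit{An introduction to Ulrich bundles}. Eur. J. Math. \textbf{4} (2018), 26--36.

\bibitem[BES]{bes} M.~Bl\"aser, D.~Eisenbud, F.-O.~Schreyer. \textit{Ulrich complexity}. Differential Geom. Appl. \textbf{55} (2017), 128--145.

\bibitem[BGS]{bgs} R.-O.~Buchweitz, G.-M.~Greuel, F.-O.~Schreyer. \textit{Cohen-Macaulay modules on hypersurface singularities II}. Invent. Math. \textbf{88} (1987), 165--182.

\bibitem[BR]{br} J.~Biswas, G.~V.~Ravindra. \textit{Arithmetically Cohen-Macaulay bundles on complete intersection varieties of sufficiently high multidegree}. Math. Z. \textbf{265} (2010), 493--509.

\bibitem[Bru]{bru} W.~Bruns. \textit{The Eisenbud-Evans generalized principal ideal theorem and determinantal ideals}. Proc. Amer. Math. Soc. \textbf{83} (1981), 19--24.

\bibitem[De]{de} P.~Deligne. \textit{Le th\'eor\`eme de Noether}. SGA 7 II, Exp.~XIX, Lecture Notes in Math. \textbf{340}, Springer, 1973.

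\bibitem[DRV]{drv} A.~Dhillon, B.~Ramanathan, J.~Visscher. \textit{A K-theory obstruction to ranks of Ulrich bundles}. arXiv:2612.10140.

\bibitem[E]{e} D.~Eisenbud. \textit{Homological algebra on a complete intersection, with an application to group representations}. Trans. Amer. Math. Soc. \textbf{260} (1980), 35--64.

\bibitem[EG]{eg} E.~G.~Evans, P.~Griffith. \textit{The syzygy problem}. Ann. of Math. \textbf{114} (1981), 323--333.

\bibitem[Er]{er} D.~Erman. \textit{A special case of the Buchsbaum-Eisenbud-Horrocks rank conjecture}. Math. Res. Lett. \textbf{17} (2010), 1079--1089.

\bibitem[ES1]{es1} D.~Eisenbud, F.-O.~Schreyer. \textit{Resultants and Chow forms via exterior syzygies}. J. Amer. Math. Soc. \textbf{16} (2003), 537--579.

\bibitem[ES2]{es2} D.~Eisenbud, F.-O.~Schreyer. \textit{Betti numbers of graded modules and cohomology of vector bundles}. J. Amer. Math. Soc. \textbf{22} (2009), 859--888.

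\bibitem[G]{g} T.~H.~Gulliksen. \textit{A change of ring theorem with applications to Poincar\'e series and intersection multiplicity}. Math. Scand. \textbf{34} (1974), 167--183.

\bibitem[HT]{ht} D.~Huybrechts, R.~P.~Thomas. \textit{Deformation-obstruction theory for complexes via Atiyah and Kodaira-Spencer classes}. Math. Ann. \textbf{346} (2010), 545--569.

\bibitem[HUB]{hub} J.~Herzog, B.~Ulrich, J.~Backelin. \textit{Linear maximal Cohen-Macaulay modules over strict complete intersections}. J. Pure Appl. Algebra \textbf{71} (1991), 187--202.

\bibitem[KM]{km} A.~Kuznetsov, D.~Markushevich. \textit{Symplectic structures on moduli spaces of sheaves via the Atiyah class}. J. Geom. Phys. \textbf{59} (2009), 843--860.

\bibitem[KRR]{krr} N.~Mohan Kumar, A.~P.~Rao, G.~V.~Ravindra. \textit{Arithmetically Cohen-Macaulay bundles on hypersurfaces}. Comment. Math. Helv. \textbf{82} (2007), 829--843.

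\bibitem[LR1]{lr1} A.~F.~Lopez, D.~Raychaudhury. \textit{Ulrich subvarieties and the non-existence of low rank Ulrich bundles on complete intersections}. Trans. Amer. Math. Soc. \textbf{379} (2026), 5809--5846. arXiv:2405.01154.

\bibitem[LR2]{lr2} A.~F.~Lopez, D.~Raychaudhury. \textit{A lower bound on the Ulrich complexity of hypersurfaces}. arXiv:2503.13396.

\bibitem[LRT]{lrt} A.~F.~Lopez, D.~Raychaudhury, Y.~Takahashi. \textit{A linear lower bound on the Ulrich complexity of hypersurfaces}. arXiv:2607.03944.

\bibitem[LT]{lt} A.~F.~Lopez, Y.~Takahashi. \textit{A lower bound on the Ulrich complexity of some complete intersections}. arXiv:2612.13195.

\bibitem[RT1]{rt1} G.~V.~Ravindra, A.~Tripathi. \textit{Rank 3 ACM bundles on general hypersurfaces in $\P^5$}. Adv. Math. \textbf{355} (2019), 106780.

\bibitem[RT2]{rt2} G.~V.~Ravindra, A.~Tripathi. \textit{On the base case of a conjecture on ACM bundles over hypersurfaces}. Geom. Dedicata \textbf{216} (2022), Paper No.~49.

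\bibitem[Sp]{sp} J.~G.~Spandaw. \textit{Noether-Lefschetz problems for vector bundles}. Math. Nachr. \textbf{169} (1994), 287--308.

\bibitem[W]{w} M.~E.~Walker. \textit{Total Betti numbers of modules of finite projective dimension}. Ann. of Math. \textbf{186} (2017), 641--646.

\end{thebibliography}

\end{document}
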